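\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HN}{\mathcal{H}_N}
\newcommand{\Sst}{\mathcal{S}_{\mathrm{stable}}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}

\title{\textbf{Convergent Dirac Ensembles of Every Signature:\\ Topological Expansion and Topological Recursion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

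\begin{document}
\maketitle

\begin{abstract}
We study random matrix geometries of arbitrary type $(p,q)$ as convergent integrals. The action is $\Tr V(D)$, where $V$ is any polynomial with $V''>0$, plus multi-trace terms of higher genus. We prove that all connected correlators have an asymptotic expansion of topological type to every order in $1/N$, with no smallness condition on the couplings. The coefficients are analytic continuations of generating series of stuffed maps, and are sums of explicit geometrically convergent series. The proof applies to every strongly convex polynomial multi-matrix model. Its main tool is an inequality which excludes outlying eigenvalues for equivariant Lipschitz functions of Gaussian matrices. For types $(1,0)$ and $(0,1)$ we deduce that the coefficients obey the blobbed topological recursion, without the hypotheses under which Azarfar and Khalkhali derived it for the formal model of type $(1,0)$.
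\end{abstract}

\tableofcontents

\section{Introduction and basics}

In a real spectral triple \cite{Connes}, the Dirac operator $D$ plays the role of the metric. When the Hilbert space is finite dimensional, the admissible Dirac operators form a finite dimensional space, and a sum over metrics becomes an ordinary integral against $e^{-\mathcal S(D)}dD$. Barrett \cite{Barrett} classified these operators for \emph{matrix geometries}, and Barrett and Glaser \cite{BG} simulated the resulting \emph{Dirac ensembles}. Types $(1,0)$ and $(0,1)$ involve one Hermitian matrix. The higher types involve several matrices which do not commute.

Azarfar and Khalkhali \cite[Theorem 9.1]{AK} showed that the correlators of type $(1,0)$ are computed by the \emph{blobbed topological recursion} of Borot \cite{Borot} (see also \cite{EO,BEO,BS}). Their theorem concerns formal integrals, and it is conditional. The weights are assumed to be tame, the two-point function is assumed to continue meromorphically and the support to be symmetric \cite[Hypothesis 7.1]{AK}, and a certain operator is assumed to be injective \cite[Hypothesis 8.1]{AK}. A formal genus expansion for the higher types is given in \cite{KP}. Recent work on the subject is surveyed in \cite{KP2}; see also \cite{GKP,DG,Bukor}.

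For convergent multi-trace integrals over \emph{one} matrix, Borot, Guionnet and Kozlowski \cite{BGK} proved an expansion to all orders, assuming that the equilibrium measure is unique and off-critical and that the energy is locally strictly convex. They noted that it is governed by the recursion of \cite{Borot}. Much less is known for \emph{several} matrices. Expansions to all orders hold near the Gaussian model \cite{GMS,MS,PS}. For convex potentials the leading order exists in various settings \cite{GS,Jekel}, and Guionnet and Shlyakhtenko \cite{GS} proved that it is analytic in the couplings under an operator inequality stronger than convexity of the action. The closest result to ours is that of Jekel, Nikitopoulos and Parraud \cite{JNP}. They obtain the expansion to order $k$ when the second derivative of the interaction satisfies a bound of order $1/k$, and they describe the removal of this dependence on $k$ as out of reach of their method.

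In this paper we prove the expansion to all orders for every strongly convex trace polynomial, however far it is from a quadratic one (Theorem \ref{thm:expansion}). This covers the Dirac ensembles of all types $(p,q)$ with $V''>0$. We also show that in every genus the formal series of stuffed maps continues analytically to the true asymptotic coefficient. To our knowledge both statements are new even for single-trace models of two matrices. For types $(1,0)$ and $(0,1)$ we then obtain the blobbed topological recursion with none of the hypotheses above, and with a closed formula for $\omega_{0,2}$ (Theorem \ref{thm:BTR}).

As in \cite{GS,JNP}, we use the Langevin dynamics to write the ensemble as a function of Gaussian noise, and as in \cite{GS} we bound derivatives in the coupling by a majorant series. Convexity controls the linearized dynamics only in the Hilbert--Schmidt norm, while the nonlinear terms require the operator norm. The new ingredient, Proposition \ref{prop:outliers}, passes from the first norm to the second. It was suggested by the ultracontractivity of the free Ornstein--Uhlenbeck semigroup \cite{Biane}. The resulting bounds are converted into an expansion by the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV,CGV}.

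Some restriction on $V$ is necessary, since quartic models with a negative quadratic coupling have phase transitions \cite{DG,Bukor}. We do not treat the non-polynomial potentials of \cite{JNP}. For several matrices we compute the coefficients by convergent series, and we do not claim a residue formula.

\begin{definition}[\cite{Barrett}]
A \emph{matrix geometry of type $(p,q)$} is a real spectral triple with algebra $\mathrm M_N(\mathbb C)$ and Hilbert space $\mathbb C^\nu\otimes \mathrm M_N(\mathbb C)$, where $\mathbb C^\nu$ is an irreducible Clifford module of signature $(p,q)$. The algebra acts by left multiplication, and the grading and real structure are induced by those of $\mathbb C^\nu$ and by $A\mapsto A^*$.
\end{definition}

\section{Random matrix geometries of type \texorpdfstring{$(p,q)$}{(p,q)}}

Let $\HN$ be the space of $N\times N$ Hermitian matrices and let $\tr=\Tr/N$. For a tuple $X$ of matrices, $\|X\|_2^2=\sum_a\tr X_a^*X_a$, and $\|X\|$ is the largest operator norm of an $X_a$. Gradients, Hessians and Lipschitz constants refer to $\|\cdot\|_2$. By \cite{Barrett,BG}, the Dirac operators of a given type are
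\begin{equation}
D=\sum_{a=1}^d\Gamma_a\otimes\big(X_a\otimes 1+e_a\,1\otimes X_a^{\mathrm t}\big),\qquad X\in\HN^d .
\end{equation}
Here $e_a=\pm1$, and the $\Gamma_a$ are fixed Hermitian $\nu\times\nu$ matrices, which we take orthonormal for the normalized trace. We consider the action
\begin{equation}\label{action}
\mathcal S=\Tr V(D)+N^2\sum_{a:\,e_a=-1}(\tr X_a)^2+\Sst ,
\end{equation}
where $V$ is a real polynomial. The middle term gives a Gaussian weight to the variables on which $D$ does not depend. As in \cite{AK}, $\Sst$ is a finite real linear combination of terms $N^{-4s}\prod_{i=1}^s\Tr D^{n_i}$ with $s\ge1$.

A \emph{trace polynomial} is a polynomial, with coefficients independent of $N$, in the normalized traces of words in $X_1,\dots,X_d$. The components of its gradient are linear combinations of words, with trace polynomials as coefficients. Since $N^{-2}\Tr D^n$ is a trace polynomial, we have
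\begin{equation}\label{general}
\mathcal S=N^2U+\Sst,\qquad \Sst=\sum_{s\ge1}N^{-2s}\Phi_s ,
\end{equation}
with finitely many real trace polynomials $U,\Phi_s$. We call $U$ \emph{strongly convex} if there is $c>0$ such that $\Hess U\ge c$ on $\HN^d$ for every $N$.

\begin{lemma}\label{lem:convex}
If $V''>0$ on $\mathbb R$, then $U$ is strongly convex, for every type $(p,q)$.
\end{lemma}
\begin{proof}
Let $v=\min V''>0$. By Klein's lemma \cite{AGZ}, $\Tr V(D)-\frac v2\Tr D^2$ is convex in $D$, and $D$ is linear in $X$. Hence
\[
\Hess U(Y,Y)\ge 2\nu v\sum_a\big(\tr Y_a^2+e_a(\tr Y_a)^2\big)+2\sum_{e_a=-1}(\tr Y_a)^2\ge2\min(\nu v,1)\|Y\|_2^2 .\qedhere
\]
\end{proof}

Until Section \ref{sec:curve}, $\mathcal S$ is \emph{any} action of the form \eqref{general} with $U$ strongly convex. Fix $c_0>0$, and for $\lambda\in[0,1]$ put
\[
U_0=\tfrac{c_0}2\|X\|_2^2,\qquad U_\lambda=(1-\lambda)U_0+\lambda U,\qquad \mathcal S_\lambda=N^2U_\lambda+\lambda\Sst .
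\]
We take $c\le c_0$, so that $\Hess U_\lambda\ge c$. Let $\rho_\lambda$ be the probability measure proportional to $e^{-N^2U_\lambda}dX$. The \emph{ensemble} is the probability measure proportional to $e^{-\mathcal S_\lambda}dX$, and $\kappa_n^\lambda$ denotes its joint cumulants. The case of interest is $\lambda=1$. If $\Sst\neq0$, the integral may diverge, and we then restrict it to $\|X\|\le R'$ for any sufficiently large constant $R'$. No restriction is needed if $\Sst\ge0$.

In the language of \cite{Borot,AK}, $N^2$ times a product of $k$ normalized traces is an elementary 2-cell of genus $0$ with $k$ boundaries, and $N^{-2s}\Phi_s$ consists of cells of genus $s+1$. By Wick's theorem, a Gaussian cumulant of cells is a finite sum over connected stuffed maps with edges of $d$ colours, and a map of genus $g$ carries the factor $N^{2-2g}$ \cite{Borot,AK,KP}. So for trace polynomials $F_1,\dots,F_n$ the \emph{formal} integral, expanded in powers of $\lambda$, gives
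\begin{equation}\label{formal}
\kappa_n^\lambda(F_1,\dots,F_n)\overset{\text{formal}}=\sum_{g\ge0}N^{2-2g-2n}\kappa_{g,n}(F_1,\dots,F_n;\lambda).
\end{equation}
The series $\kappa_{g,n}\in\mathbb C[[\lambda]]$ counts stuffed maps of genus $g$, with a weight $\lambda$ for each unmarked cell.

Below, $C$ denotes constants which do not depend on $N$ or $\lambda$. We need one standard estimate.

\begin{lemma}\label{lem:tail}
Let $Z\in\HN$ be random, with a law invariant under unitary conjugation and $|\E\tr Z|\le L$. Suppose that $\PP(|v^*Zv-\E v^*Zv|>Lu)\le2e^{-Nu^2/2}$ for all unit vectors $v$ and all $u\geq0$. Then $\PP(\|Z\|>L(8+2u))\le2e^{-Nu^2/2}$ for $u\ge0$.
\end{lemma}
\begin{proof}
We have $\E v^*Zv=\E\tr Z$. The unit sphere has a $\frac14$-net with at most $81^N$ points, and $\|Z\|\le2\max|v^*Zv|$ over the net. Finally, $81^Ne^{-N(3+u)^2/2}\le e^{-Nu^2/2}$.
\end{proof}

The function $v^*X_av$ is $\sqrt N$-Lipschitz, and $\rho_\lambda$ is strongly log-concave, so the concentration hypothesis holds for $X_a$ under $\rho_\lambda$ \cite{AGZ}. Integration by parts gives $\E\langle X,\nabla U_\lambda(X)\rangle=d$, which bounds $\E\|X\|_2^2$ by strong convexity. Therefore
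\begin{equation}\label{moments}
\rho_\lambda\big(\|X\|>C(1+u)\big)\le2d\,e^{-Nu^2/2},\qquad (\E\|X\|^j)^{1/j}\le C\big(1+\sqrt{j/N}\big).
\end{equation}

\section{Equivariant functions of Gaussian matrices}

Let $\mathfrak E$ be a finite product of copies of $\HN$, with the Gaussian law $\PP$ proportional to $e^{-N^2\|G\|_2^2/2}dG$. \emph{No constant in this section depends on the number of copies.} The coordinates $\xi_\alpha$ of $NG$ in an orthonormal basis are independent standard Gaussians, and we write $\partial_\alpha=\partial/\partial\xi_\alpha$. The group $\mathrm U_N$ acts on $\mathfrak E$ by simultaneous conjugation. A matrix-valued function $w$ is \emph{equivariant} if $w(uGu^*)=uw(G)u^*$. Put
\[
\mathscr D(w)=\E\sum_\alpha\|\partial_\alpha w\|_2^2,\qquad \|w\|_{L^t}=(\E\tr|w|^t)^{1/t}.
\]

\begin{lemma}\label{lem:nash}
For every $n\ge1$ there is $K_n$, independent of $N$, such that every equivariant $w:\mathfrak E\to\HN$ in the Gaussian Sobolev space satisfies
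\[
\|w\|_{L^2}^2\le \tfrac1n\mathscr D(w)+K_n\|w\|_{L^{4/3}}^2 .
\]
\end{lemma}
\begin{proof}
The Wiener chaos components of $w$ are equivariant. Let $Z$ be the component of degree $k$. It is given by a $\mathrm U_N$-invariant tensor $T_{ij;\alpha_1\dots\alpha_k}$, symmetric in the $\alpha$'s, and $\|Z\|_{L^2}^2=k!\,|T|^2/N$, where $|\cdot|$ is the Euclidean norm.

For $0\le r\le k$, view $T$ as a matrix $M_r$ with row index $(i,\alpha_1,\dots,\alpha_{k-r})$ and column index $(j,\alpha_{k-r+1},\dots,\alpha_k)$. Then $M_rM_r^*$ commutes with the action of $\mathrm U_N$ on $\mathbb C^N\otimes\mathfrak E_{\mathbb C}^{\otimes(k-r)}$. The scalar matrix $e^{2\pi i/N}$ acts on this space as multiplication by $e^{2\pi i/N}$. It is the commutator of the clock and shift matrices, so it has determinant $1$ on every invariant subspace. Hence every eigenvalue of $M_rM_r^*$ has multiplicity divisible by $N$. Since $\Tr M_rM_r^*=|T|^2$, we get $|M_rM_r^*|^2\le|T|^4/N$.

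By the product formula for multiple Wiener integrals \cite{Nualart}, $ZZ^*$ is the sum over $r$ of $r!\binom kr^2$ times the multiple integral of order $2k-2r$ of $M_rM_r^*$. Thus
\[
\|Z\|_{L^4}^4=\|ZZ^*\|_{L^2}^2\le C_k|T|^4/N^2\le C_k\|Z\|_{L^2}^4 .
\]
Let $\Pi$ be the projection on the chaoses of degree less than $n$. It follows that $\|\Pi w\|_{L^4}\le K_n^{1/2}\|\Pi w\|_{L^2}$ for a suitable $K_n$. By H\"older's inequality, $\|\Pi w\|_{L^2}^2\le\|w\|_{L^{4/3}}\|\Pi w\|_{L^4}$, so $\|\Pi w\|_{L^2}^2\le K_n\|w\|_{L^{4/3}}^2$. Finally, $\|w-\Pi w\|_{L^2}^2\le\mathscr D(w)/n$.
\end{proof}

\begin{lemma}\label{lem:small}
For every $\eta>0$ there are $\varepsilon>0$ and $N_0$ such that, for $N\ge N_0$, every equivariant $1$-Lipschitz map $Z:\mathfrak E\to\HN$ with $\|Z\|_{L^2}\le\varepsilon$ satisfies $\E\|Z\|\le\eta$.
\end{lemma}
\begin{proof}
Let $m_t=\E\tr|Z|^t$, and assume $\varepsilon\le1$. Gaussian concentration and Lemma \ref{lem:tail} give an absolute constant $C_0\ge2$ with $m_t\le C_0^t$ for $t\le N$. The Lipschitz condition implies that, almost everywhere,
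\begin{equation}\label{lip}
\sum_\alpha|\tr(B\,\partial_\alpha Z)|^2\le N^{-2}\|B\|_2^2\qquad\text{for all }B\in\mathrm M_N(\mathbb C).
\end{equation}
We use this twice. First, with the Poincar\'e inequality it gives $\operatorname{Var}(\tr Z^i)\le i^2N^{-2}C_0^{2i}$ for $2i\le N$. Second, taking $B$ of rank one, we get $\sum_\alpha|(\partial_\alpha Z)_{ij}|^2\le1/N$ in an eigenbasis of $Z$. Hence, if $z_1,\dots,z_N$ are the eigenvalues and $4k\le N$,
\begin{align}
\mathscr D(Z^k)&\le\E\,\frac1{N^2}\sum_{i,j}\Big(\frac{z_i^k-z_j^k}{z_i-z_j}\Big)^2
=\sum_{i+l=2k-2}(\min(i,l)+1)\,\E[\tr Z^i\tr Z^l]\notag\\
&\le\sum_{i+l=2k-2}(\min(i,l)+1)\,m_im_l+2k^4N^{-2}C_0^{2k}.\label{energy}
\end{align}

Fix $s\in(0,1)$, and let $k_N$ be the largest integer with $(C_0/s)^{2k_N}\le N^{3/2}$. We claim that, for suitable $b\in(0,1]$ and $\varepsilon$, and for large $N$,
\begin{equation}\label{claim}
m_{2k}\le b\,s^{2k}k^{-3}\qquad(1\le k\le k_N).
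\end{equation}
We have $m_1\le\varepsilon$, $m_2\le\varepsilon^2$ and $m_4\le(m_2m_6)^{1/2}\le\varepsilon C_0^3$. So once $b$ is chosen, a small $\varepsilon$ gives $m_1\le bs$ and the cases $k=1,2$.

Let $k\ge3$, and assume \eqref{claim} for smaller indices. H\"older's inequality between consecutive even integers gives $m_t\le64\,b\,s^tt^{-3}$ for all real $t\in[2,2k-2]$, and this also holds for $t=1$. The last sum in \eqref{energy} is therefore at most
\[
2m_{2k-2}+2\cdot64^2\,b^2s^{2k-2}(k-1)^{-3}\sum_{i\ge1}(i+1)i^{-3}\le C_1b\,s^{2k-2}k^{-3},
\]
with $C_1$ absolute. Since $4k/3\le2k-2$, we also have $m_{4k/3}^{3/2}\le512\,b^{3/2}s^{2k}k^{-3}$. Lemma \ref{lem:nash} for $w=Z^k$ now gives
\[
m_{2k}\le b\,s^{2k}k^{-3}\Big(\frac{C_1}{ns^2}+512K_n\sqrt b+\frac{2k^7}{b\sqrt N}\Big).
\]
Choose $n$, then $b$, then $N_0$, so that each term in the bracket is at most $1/3$. This is possible because $k_N=O(\log N)$, and it proves \eqref{claim}.

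It follows that $\E\|Z\|\le(Nm_{2k_N})^{1/(2k_N)}\le sN^{1/(2k_N)}$. The right side tends to $s^{1/3}C_0^{2/3}$, which is less than $\eta$ if $s$ was chosen small enough.\footnote{Playing a variance of order $N^{-2}$ against the weight $N^{-1}$ of one eigenvalue goes back to \cite{HT}.}
\end{proof}

\begin{proposition}\label{prop:outliers}
For every $\eta>0$ there are $C_\eta,\gamma_\eta>0$ such that the following holds for all $N$ larger than a constant depending on $\eta$. Let $\Omega\subset\mathfrak E$ be closed and invariant. Let $Z:\Omega\to\HN$ be equivariant and $\ell$-Lipschitz, with $\|Z\|_2\le\sigma$ on $\Omega$. Then there is a closed invariant $\Omega'\subset\Omega$ with $\PP(\Omega\setminus\Omega')\le e^{-\gamma_\eta N}$, on which
\[
\|Z\|\le\eta\,\ell+C_\eta\,\sigma .
\]
\end{proposition}
\begin{proof}
Extend $Z$ to $\mathfrak E$ by Kirszbraun's theorem, average the extension over $\mathrm U_N$, and compose it with the projection onto the ball $\|\cdot\|_2\le\sigma$. The result $\tilde Z$ is an equivariant $\ell$-Lipschitz extension of $Z$. Take $\varepsilon$ from Lemma \ref{lem:small} for $\eta/2$, and put $L=\ell+\sigma/\varepsilon$. Then $\E\|\tilde Z\|\le\eta L/2$. As a function of $\xi$, the norm $\|\tilde Z\|$ is $L/\sqrt N$-Lipschitz, so $\PP(\|\tilde Z\|>\eta L)\le e^{-\eta^2N/8}$.
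\end{proof}

\section{Dependence on the coupling}

For a trace polynomial $F$, let $f_N(\lambda)=\int F\,d\rho_\lambda$. This is a smooth function on $[0,1]$, and
\begin{equation}\label{derivative}
f_N^{(m)}(\lambda)=(-N^2)^m\,\kappa_{m+1}(F,U-U_0,\dots,U-U_0),
\end{equation}
where the cumulant is taken under $\rho_\lambda$.

\begin{proposition}\label{prop:analytic}
There is $r>0$, depending only on $U$ and $c_0$, such that for every trace polynomial $F$ and all large $N$,
\[
|f_N^{(m)}(\lambda)|\le C_F\,m!\,r^{-m}\qquad(0\le\lambda\le1,\quad 0\le m\le N^{1/3}).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a discrete Langevin dynamics.} Let $h=e^{-\gamma N}$ and $J=\lceil N/h\rceil$, where $\gamma>0$ will be fixed in Step 3. No constant $C$ depends on $\gamma$. Let $\pi$ be the nearest-point projection of $\HN^d$ onto the convex set $\mathfrak B=\{\|X\|\le R\}$, where $R$ is chosen below. Choose $\Lambda$, independent of $N$ and $\lambda$, with $\Hess U_\lambda\le\Lambda$ on $\mathfrak B$. Take $N$ so large that $\Lambda h\le1$, and put
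\[
\Theta_\lambda(X)=(1-\Lambda h)X+h\big(\Lambda\,\pi X-\nabla U_\lambda(\pi X)\big).
\]
This map is equivariant and $(1-ch)$-Lipschitz, and it equals $X-h\nabla U_\lambda(X)$ on $\mathfrak B$. On the Gaussian space $\mathfrak E=(\HN^d)^J$, with points $G=(G_0,\dots,G_{J-1})$, define
\begin{equation}\label{chain}
Y_0^\lambda=0,\qquad Y^\lambda_{j+1}=\Theta_\lambda(Y^\lambda_j)+\sqrt{2h}\,G_j .
\end{equation}
By the Cauchy--Schwarz inequality, $Y_j^\lambda$ is a $\sqrt{2/c}$-Lipschitz function of $G$. Also
\[
\E\|Y^\lambda_{j+1}\|_2^2\le(1-ch)\E\|Y^\lambda_j\|_2^2+h\big(\|\nabla U(0)\|_2^2/c+2d\big),
\]
so $\E\|Y_j^\lambda\|_2^2$ is bounded. Neither bound depends on $R$. By Lemma \ref{lem:tail} and \eqref{moments}, we can fix $R$ so that each $Y_j^\lambda$, and also a sample of $\rho_\lambda$, has norm at most $R-1$ outside an event of probability $2de^{-N}$.

Let $X_t$ be the stationary solution, with law $\rho_\lambda$, of $dX_t=-\nabla U_\lambda(X_t)dt+\sqrt2\,dB_t$, where the Brownian motion has increments $B_{(j+1)h}-B_{jh}=\sqrt h\,G_j$. By \eqref{moments} and H\"older's inequality, $\nabla U_\lambda(X_t)-\nabla U_\lambda(X_{t'})$ is $O(|t-t'|^{1/2})$ in $L^2$ for $|t-t'|\le1$. Hence $X_{jh}$ satisfies the recursion in \eqref{chain} up to an error of $L^2$ norm at most $Ch(h^{1/2}+e^{-N/4})$ per step. The second term accounts for the event $X_{jh}\notin\mathfrak B$. By contraction,
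\begin{equation}\label{coupling}
\big(\E\|X_{Jh}-Y_J^\lambda\|_2^2\big)^{1/2}\le C\big(e^{-cN}+h^{1/2}+e^{-N/4}\big).
\end{equation}

\emph{Step 2: the linearized dynamics.} Fix $\lambda_0\in[0,1]$. Write $Y_j=Y_j^{\lambda_0}$ and $H_j=\Hess U_{\lambda_0}(Y_j)$, and let $\Omega_0=\{\max_j\|Y_j\|\le R-1\}$. For a function $Z$ on $\Omega\subset\Omega_0$, whose values are matrices or tuples of matrices, put
\[
|Z|_\Omega=\sup_\Omega\|Z\|+\operatorname{Lip}_\Omega(Z).
\]
For matrix-valued functions this norm is submultiplicative, and $|(\tr Z)1|_\Omega\le|Z|_\Omega$.

We claim that there are $A,\gamma_1>0$, independent of $h$, $N$ and $\lambda_0$, with the following property. Let $\Omega\subset\Omega_0$ be closed and invariant, and let $S_j:\Omega\to\HN^d$ be equivariant with $|S_j|_\Omega\le\sigma$. Define
\begin{equation}\label{linear}
Z_0=0,\qquad Z_{j+1}=(1-hH_j)Z_j-hS_j .
\end{equation}
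Then $\max_{j\le J}|Z_j|_{\Omega'}\le A\sigma$ for a closed invariant $\Omega'\subset\Omega$ with $\PP(\Omega\setminus\Omega')\le dJe^{-\gamma_1N}$.

Indeed, $c\le H_j\le\Lambda$ gives $\|Z_j\|_2\le\sqrt d\,\sigma/c$ on $\Omega$. Since $U$ is a trace polynomial and $Y_j$ is Lipschitz, there is $C_2>0$ such that
\[
\|(H_j(G)-H_j(G'))Z\|_2\le C_2\|Z\|\,\|G-G'\|_2\qquad(G,G'\in\Omega_0).
\]
Put $\eta=c/(2C_2)$, $\gamma_1=\gamma_\eta$, $\sigma'=C_\eta\sqrt d\,\sigma/c$ and $\ell=2(C_2\sigma'+\sigma)/c$. Suppose that $Z_j$ is $\ell$-Lipschitz on the set constructed so far. We apply Proposition \ref{prop:outliers} to its $d$ components. After removing a set of probability at most $de^{-\gamma_1N}$, we have $\|Z_j\|\le\eta\ell+\sigma'$. On the remaining set, \eqref{linear} gives
\[
\operatorname{Lip}(Z_{j+1})\le(1-ch)\ell+h\big(C_2(\eta\ell+\sigma')+\sigma\big)=\ell .
\]
The claim follows by induction on $j$.

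\emph{Step 3: Taylor coefficients.} On $\Omega_0$, solve the recursion
\begin{equation}\label{seriesrec}
Y_0(z)=0,\qquad Y_{j+1}(z)=Y_j(z)-h\nabla U_{\lambda_0+z}(Y_j(z))+\sqrt{2h}\,G_j
\end{equation}
in formal series $Y_j(z)=Y_j+\sum_{m\ge1}Y_j^{(m)}z^m$. The coefficients are Hermitian and equivariant. We have
\[
\nabla U_{\lambda_0+z}(Y_j+u)=\nabla U_{\lambda_0}(Y_j)+H_ju+\mathcal R_j(z,u),
\]
where every monomial of $\mathcal R_j$ contains $z$ or at least two factors $u$. So $Y_j^{(m)}$ solves \eqref{linear} with
\[
S_j=[z^m]\,\mathcal R_j\Big(z,\sum_{1\le i<m}Y_j^{(i)}z^i\Big).
\]
Apply Step 2 successively for $m=1,\dots,N$. We get sets $\Omega_0\supset\Omega_1\supset\dots\supset\Omega_N$ such that the numbers $a_m=\max_j|Y_j^{(m)}|_{\Omega_m}$ satisfy
\[
a_m\le[z^m]\,Q\Big(z,\sum_{1\le i<m}a_iz^i\Big),\qquad Q(z,u)=C(z+u^2)(1+u)^{\deg U}.
\]
By the implicit function theorem, $u=Q(z,u)$ has an analytic solution with $u(0)=0$, and by induction $a_m\le[z^m]u$. Choose $r\in(0,\frac12)$ so that the series of $u$ converges at $2r$, with $u(2r)\le1$. Now fix $\gamma=\min(\gamma_1,1)/4$. For large $N$,
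\[
\PP(\Omega_N^c)\le2dJe^{-N}+NdJe^{-\gamma_1N}\le e^{-\gamma N}.
\]

Let $\tilde Y_j(z)$ be the truncation of $Y_j(z)$ at degree $N$. On $\Omega_N$ we have $\|\tilde Y_j(z)\|\le R$ for all complex $|z|\le2r$. The defect of $\tilde Y_j$ in \eqref{seriesrec} is $h$ times the part of degree greater than $N$ of $\nabla U_{\lambda_0+z}(\tilde Y_j(z))$. By Cauchy's estimates it is at most $Ch2^{-N}$ for $|z|\le r$.

Let $\mathcal I=[0,1]\cap[\lambda_0-r,\lambda_0+r]$, and let $\lambda=\lambda_0+z\in\mathcal I$. Then $\tilde Y_j(z)\in\mathfrak B$ on $\Omega_N$, and contraction of $\Theta_\lambda$ gives $\|\tilde Y_J(z)-Y_J^\lambda\|_2\le C2^{-N}$ there. Consider the polynomial
\[
\phi(\lambda)=\E\big[\mathbf 1_{\Omega_N}F(\tilde Y_J(\lambda-\lambda_0))\big].
\]
By \eqref{coupling}, \eqref{moments} and the Cauchy--Schwarz inequality, there is $\gamma_2>0$ such that
\begin{equation}\label{approx}
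|\phi|\le C_F\ \text{ on the disc }|\lambda-\lambda_0|\le2r,\qquad |f_N-\phi|\le C_Fe^{-\gamma_2N}\ \text{ on }\mathcal I .
\end{equation}

\emph{Step 4: derivatives.} Let $1\le m\le N^{1/3}$ and $v=f_N-\phi$. Expand the cumulant in \eqref{derivative} in moments, and use H\"older's inequality and \eqref{moments}. With Cauchy's estimates for $\phi$, this gives the crude bound $|v^{(m+1)}|\le N^{4(m+2)}$ on $\mathcal I$ for large $N$. Take the $m$-th difference quotient of $v$ at $\lambda_0$, with step $t=e^{-\gamma_2N/(m+1)}$, in a direction which stays in $\mathcal I$. It is an average of values of $v^{(m)}$ within distance $mt$ of $\lambda_0$. Therefore
\[
|v^{(m)}(\lambda_0)|\le(2/t)^mC_Fe^{-\gamma_2N}+mtN^{4(m+2)}=t\big(2^mC_F+mN^{4(m+2)}\big)\le1
\]
for large $N$, because $t\le\exp(-\gamma_2N^{2/3}/2)$. Since $|\phi^{(m)}(\lambda_0)|\le C_Fm!(2r)^{-m}$ and all constants are uniform in $\lambda_0$, the proposition follows. The case $m=0$ is contained in \eqref{approx}.
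\end{proof}

\section{Topological expansion of the correlators}

With $r$ as in Proposition \ref{prop:analytic}, put
\begin{equation}\label{psi}
\delta=r/4,\qquad \beta=1-e^{-1-1/\delta},\qquad\psi(\zeta)=-\delta\log(1-\beta\zeta),\qquad \zeta_\lambda=(1-e^{-\lambda/\delta})/\beta .
\end{equation}
The map $\psi$ is univalent near the closed unit disc $\overline{\mathbb D}$. For $\lambda\in[0,1]$ we have $\psi(\zeta_\lambda)=\lambda$ and $0\le\zeta_\lambda\le\zeta_1<1$.\footnote{A substitution of this form is used for partition functions in \cite{Barvinok}. The next proof uses the classical device of an almost analytic extension.}

\begin{lemma}\label{lem:continuation}
Let $f\in C^M[0,1]$ satisfy $|f^{(m)}|\le B\,m!\,r^{-m}$ for $m\le M$. Let $b_k$, $k<M$, be the coefficients of the composition of the Taylor series of $f$ at $0$ with $\psi$. Then, for $n<M$ and $\lambda\in[0,1]$,
\[
|b_n|\le CB,\qquad\Big|f(\lambda)-\sum_{k<n}b_k\zeta_\lambda^k\Big|\le CB\,\zeta_1^n ,
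\]
where $C$ depends only on $r$.
\end{lemma}
\begin{proof}
For $z\in\mathbb C$, let $x_z$ be the nearest point of $[0,1]$, and put
\[
\tilde f(z)=\sum_{m<M}f^{(m)}(x_z)(z-x_z)^m/m!\,.
\]
This function is locally Lipschitz. It is holomorphic where $\operatorname{Re}z\notin[0,1]$, and $\bar\partial\tilde f(x+iy)=\frac12f^{(M)}(x)(iy)^{M-1}/(M-1)!$ for $0<x<1$. On $\overline{\mathbb D}$ we have $-\delta\le\operatorname{Re}\psi\le1+\delta$ and $|\operatorname{Im}\psi(\zeta)|\le\pi\delta|\zeta|/2$. Hence $\varphi=\tilde f\circ\psi$ satisfies
\[
|\varphi|\le2B,\qquad|\bar\partial\varphi(\zeta)|\le CB|\zeta|^{M-1},\qquad\varphi(\zeta)=\sum_{k<M}b_k\zeta^k+O(|\zeta|^M).
\]
The function $\chi(\zeta)=\zeta^{-n}\big(\varphi(\zeta)-\sum_{k<n}b_k\zeta^k\big)$ is continuous, with $\chi(0)=b_n$. Apply the Cauchy--Pompeiu formula to it at $\zeta_\lambda$. The negative powers $\zeta^{k-n}$ contribute nothing to the boundary integral, so
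\[
\chi(\zeta_\lambda)=\frac1{2\pi i}\oint_{|\zeta|=1}\frac{\varphi(\zeta)\,d\zeta}{\zeta^n(\zeta-\zeta_\lambda)}-\frac1\pi\int_{\mathbb D}\frac{\bar\partial\varphi(\zeta)\,d^2\zeta}{\zeta^n(\zeta-\zeta_\lambda)} .
\]
Both terms are at most $CB$. This gives the second estimate, and the case $\lambda=0$ gives the first.
\end{proof}

\begin{theorem}\label{thm:expansion}
Let $\mathcal S$ be an action \eqref{general} with $U$ strongly convex. In particular, $\mathcal S$ may be the action \eqref{action} of any type $(p,q)$, with $V''>0$. Let $F_1,\dots,F_n$ be trace polynomials.
\begin{enumerate}
\item[(i)] For every $g$, the generating series $\kappa_{g,n}(F_1,\dots,F_n;\lambda)$ converges near $0$ and continues holomorphically to the domain $\psi(\mathbb D)\supset[0,1]$. This domain depends only on $U$ and $c_0$. In particular,
\[
\kappa_{g,n}(1)=\sum_{k\ge0}\zeta_1^k\,[\zeta^k]\,\kappa_{g,n}(\psi(\zeta)).
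\]
This series converges geometrically, and each of its terms is a finite sum over stuffed maps.
\item[(ii)] For every $g_0\ge0$, uniformly in $\lambda\in[0,1]$, the cumulants of the convergent ensemble satisfy
\[
\kappa_n^\lambda(F_1,\dots,F_n)=\sum_{g<g_0}N^{2-2g-2n}\kappa_{g,n}(F_1,\dots,F_n;\lambda)+O\big(N^{2-2g_0-2n}\big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose first that $n=1$ and $\Sst=0$. By \eqref{derivative} and \eqref{formal}, $f_N^{(m)}(0)$ is a polynomial in $N^{-2}$. Its degree is $O(m+1)$, since the Gaussian mean of a trace polynomial of degree $j$ has degree at most $j$ in $N^{-2}$. So the coefficients of Lemma \ref{lem:continuation} for $f_N$ are the values $b_k(N^{-2})$ of polynomials $b_k(x)=\sum_gb_{k,g}x^g$ of degree at most $d_k=C(k+1)$. By construction, $\sum_kb_{k,g}\zeta^k=\kappa_{g,1}(F;\psi(\zeta))$ as formal series.

Let $N_k=A_0(k+1)^3$, where the integer $A_0$ is so large that $N_k\ge4d_k^2$ and Proposition \ref{prop:analytic} applies for $N\ge A_0$. Lemma \ref{lem:continuation}, with $M=\lfloor N^{1/3}\rfloor$, gives $|b_k(N^{-2})|\le C$ for all $N\ge N_k$.

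We now argue as in \cite{CGTV}. Let $\|\cdot\|_\infty$ be the supremum on $[0,N_k^{-2}]$. Every point of this interval is within $N_k^{-3}$ of some $N^{-2}$ with $N\ge N_k$. Markov's inequality gives $\|b_k'\|_\infty\le2d_k^2N_k^2\|b_k\|_\infty$. Hence $\|b_k\|_\infty\le C+\frac12\|b_k\|_\infty$, and repeated use of Markov's inequality yields
\begin{equation}\label{markov}
\|b_k^{(g)}\|_\infty\le C_g(k+1)^{8g}.
\end{equation}
In particular $|b_{k,g}|\le C_g(k+1)^{8g}$, which proves (i).

Given a large $N$, let $k_*$ be the largest integer with $N_{k_*}\le N$. It is of order $N^{1/3}$. By Lemma \ref{lem:continuation}, Taylor's formula and \eqref{markov},
\[
f_N(\lambda)=\sum_{g<g_0}N^{-2g}\sum_{k<k_*}b_{k,g}\zeta_\lambda^k+O\Big(N^{-2g_0}\sum_k(k+1)^{8g_0}\zeta_1^k\Big)+O(\zeta_1^{k_*}).
\]
Completing the sums over $k$ costs less than any power of $1/N$. This proves (ii).

If $\Sst\ne0$, the mean of $F$ is
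\[
\int_{\|X\|\le R'}Fe^{-\lambda\Sst}d\rho_\lambda\Big/\int_{\|X\|\le R'}e^{-\lambda\Sst}d\rho_\lambda .
\]
On the domain of integration, $\Sst=O(N^{-2})$. Expand the exponentials to a finite order, and remove the cutoff by \eqref{moments}, at an exponentially small cost. If $\Sst\ge0$ and there is no cutoff, the Taylor remainder is bounded by a power of $\Sst$. In both cases, the result just proved gives an expansion in $N^{-2}$ with coefficients holomorphic on $\psi(\mathbb D)$. Their Taylor series are the formal ones, because the formal integral is computed by the same operations.

Finally, cumulants are polynomials in means of trace polynomials, so they have expansions of the same kind. By \eqref{formal}, the coefficient of $N^{-2j}$ in $\kappa_n^\lambda$ has zero Taylor series when $j<n-1$. Being holomorphic on $\psi(\mathbb D)$, it vanishes identically.
\end{proof}

Since $N^{-2}\Tr D^k$ is a trace polynomial, the theorem expands all the correlators of the spectrum of $D$. Integrating the mean of $\partial_\lambda\mathcal S_\lambda$ gives the expansion of the free energy relative to the Gaussian one.

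As an example, take $V(x)=t_2x^2+t_4x^4$ with $t_2>0$ and $t_4\ge0$, as in \cite{BG}. Rescaling the scalar and traceless parts of each $X_a$ turns the quadratic part of $U$ into $U_0$, and it preserves trace polynomials and strong convexity. After this change of variables, $\lambda$ multiplies $t_4$. So in every signature and every genus the coefficients are real analytic on $0\le t_4<\infty$: the model has no large $N$ phase transition for $t_2>0$.

\section{Schwinger-Dyson equations and spectral curve}\label{sec:curve}

From now on the type is $(1,0)$ or $(0,1)$, $V''>0$, and $X=H$ is a single matrix. If $\mu_H$ is its empirical spectral measure, then $U_\lambda=\iint T_\lambda\,d\mu_H\,d\mu_H$, where
\[
T_\lambda=\lambda T+(1-\lambda)\tfrac{c_0}4(x^2+y^2),\qquad
T(x,y)=\begin{cases}V(x+y)&\text{for type }(1,0),\\ \frac12\big(V(x-y)+V(y-x)\big)+xy&\text{for type }(0,1).\end{cases}
\]
In both cases $\partial_x^2T_\lambda>0$. Let $\sW(x)=\sum_{k\ge0}x^{-k-1}\Tr H^k$. The differential of the action is $d\mathcal S_\lambda(Y)=\Tr(\sA(H)Y)$, where
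\[
\sA(x)=2\Tr\partial_xT_\lambda(x,H)+\sA^{\mathrm{st}}(x).
\]
Here $\sA^{\mathrm{st}}$ comes from $\lambda\Sst$. It is a polynomial in $x$ whose coefficients are sums of trace polynomials multiplied by $N^{-2s-1}$, $s\ge1$.

Let $I$ be a set of $n-1$ indices. We define $W_{g,n}(x,x_I)$, $A_{g,n}(x;x_I)$ and $A^{\mathrm{st}}_{g,n}(x;x_I)$ as the coefficients of $N^{2-2g-n}$ in the joint cumulant of the $\sW(x_i)$, $i\in I$, with $\sW(x)$, $\sA(x)$ and $\sA^{\mathrm{st}}(x)$ respectively. They are formal Laurent series at infinity, and by Theorem \ref{thm:expansion} their coefficients exist and are analytic in $\lambda\in[0,1]$.\footnote{To compare with \cite{AK}, take $c_0=1/t$ and multiply our $W_{g,n}$ by $t^{2-2g-n}$.} We have
\begin{equation}\label{Agn}
A_{g,n}=\mathcal OW_{g,n}+A^{\mathrm{st}}_{g,n},\qquad\mathcal OW(x)=[y^{-1}]\ 2\,\partial_xT_\lambda(x,y)W(y).
\end{equation}

Expanding cumulants of products of traces expresses $A^{\mathrm{st}}_{g,n}$ as a sum of products of correlators $W_{g_i,n_i}$, in which some variables are paired with polynomials. Consider a term of $\sA^{\mathrm{st}}$ with $k$ traces, distributed among $j\le k$ correlators. Counting powers of $N$ gives $g=s+1+k-j+\sum_i g_i$, and $n_i\le n+k-j$. Hence $A^{\mathrm{st}}_{g,n}$ vanishes for $g\le1$, and it involves only correlators with $2g_i+n_i<2g+n$. It is the potential for higher topologies of \cite{Borot,AK}, up to sign and one derivative.

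Integration by parts along the vector field $(x-H)^{-1}$ gives the Schwinger-Dyson equations of \cite{Borot,AK}. They state that
\begin{align}
L_{g,n}={}&(W-A)_{g-1,n+1}(x;x,x_I)+\sum_{J\subseteq I,\ 0\le f\le g}W_{f,|J|+1}(x,x_J)\,(W-A)_{g-f,n-|J|}(x;x_{I\setminus J})\notag\\
&+\sum_{i\in I}\partial_{x_i}\frac{W_{g,n-1}(x,x_{I\setminus i})-W_{g,n-1}(x_i,x_{I\setminus i})}{x-x_i}\qquad\text{is a polynomial in }x.\label{SDE}
\end{align}
These equations hold for the formal integral. By analyticity, they hold for all $\lambda\in[0,1]$.

\begin{lemma}\label{lem:unique}
Let $(g,n)\ne(0,1)$. Let $\tilde W(x,x_I)=O(x^{-2})$ be a series whose coefficients are analytic in $\lambda$ on a nontrivial subinterval of $[0,1]$ containing $0$. If \eqref{SDE} holds there with $\tilde W$ in place of $W_{g,n}$, and $\mathcal O\tilde W+A_{g,n}^{\mathrm{st}}$ in place of $A_{g,n}$, then $\tilde W=W_{g,n}$ on that interval.
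\end{lemma}
\begin{proof}
The difference $u=\tilde W-W_{g,n}$ is $O(x^{-2})$, and $(2W_{0,1}-A_{0,1})u-W_{0,1}\mathcal Ou$ is a polynomial in $x$. At $\lambda=0$ we have $A_{0,1}=c_0x$, and $\mathcal O$ kills series which are $O(x^{-2})$. If $u\neq0$, let $u_m$ be its first nonzero Taylor coefficient in $\lambda$. Then $(2W_{0,1}|_{\lambda=0}-c_0x)u_m$ is a polynomial and is $O(x^{-1})$. So $u_m=0$, a contradiction.
\end{proof}

The next statement is the usual one-cut argument for a convex potential.

\begin{proposition}\label{prop:onecut}
For $\lambda\in[0,1]$ we have
\[
2W_{0,1}(x)=A_{0,1}(x)-M(x)\sqrt{(x-\mathfrak a)(x-\mathfrak b)},
\]
where $\mathfrak a<\mathfrak b$ and $M$ is a polynomial which is positive on $\mathbb R$. The endpoints and the coefficients of $M$ are analytic in $\lambda$.
\end{proposition}
\begin{proof}
By \eqref{moments}, $W_{0,1}$ is the Stieltjes transform of a compactly supported probability measure $\mu$. Thus $A_{0,1}'(x)=2\int\partial_x^2T_\lambda(x,y)\,d\mu(y)>0$. Put $y(x)=2W_{0,1}-A_{0,1}$. By \eqref{SDE}, $P=y^2$ is a real polynomial. So $\mu$ has density $\sqrt{\max(-P,0)}/(2\pi)$, and its support is a finite union of intervals, with $P=0$ at their endpoints. In a gap between two intervals, $y$ would be strictly decreasing and would vanish at both ends. Hence the support is one interval $[\mathfrak a,\mathfrak b]$.

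The function $M=-y/\sqrt{(x-\mathfrak a)(x-\mathfrak b)}$ has no jump across this interval and is bounded near its ends. It is therefore a polynomial, namely the polynomial part of $A_{0,1}/\sqrt{(x-\mathfrak a)(x-\mathfrak b)}$:
\[
M(x)=\int_{\mathfrak a}^{\mathfrak b}\frac{A_{0,1}(x)-A_{0,1}(t)}{x-t}\,\frac{dt}{\pi\sqrt{(t-\mathfrak a)(\mathfrak b-t)}}>0\qquad(x\in\mathbb R).
\]
So $\mathfrak a$ and $\mathfrak b$ are the only real roots of $P$, and they are simple. The coefficients of $P$ are analytic in $\lambda$, and the last assertion follows.
\end{proof}

The \emph{spectral curve} is $\mathbb{CP}^1$, with $x(z)=\frac{\mathfrak a+\mathfrak b}2+\frac{\mathfrak b-\mathfrak a}4(z+z^{-1})$ and the involution $\iota(z)=1/z$. The region $|z|>1$ corresponds to the complement of $\Gamma=[\mathfrak a,\mathfrak b]$. Near $z_i=\infty$, put
\[
\omega_{g,n}(z_1,\dots,z_n)=\Big(W_{g,n}(x_1,\dots,x_n)+\frac{\delta_{g,0}\delta_{n,2}}{(x_1-x_2)^2}\Big)dx_1\cdots dx_n,\qquad x_i=x(z_i).
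\]
By Proposition \ref{prop:onecut}, $\omega_{0,1}$ is rational. The form $\Delta(z)=\omega_{0,1}(z)-\omega_{0,1}(\iota z)$ has double zeros at $\pm1$ and no other zeros on the unit circle. Define
\begin{equation}\label{Egn}
\mathcal E_{g,n}(z;z_I)=\omega_{g-1,n+1}(z,\iota z,z_I)+\sum_{\substack{J\subseteq I,\ 0\le f\le g\\(J,f)\ne(\emptyset,0),(I,g)}}\omega_{f,|J|+1}(z,z_J)\,\omega_{g-f,n-|J|}(\iota z,z_{I\setminus J}).
\end{equation}

We call $\omega_{g,n}$ \emph{regular} if it is rational, if $W_{g,n}$ is holomorphic on $(\mathbb C\setminus\Gamma)^n$, if $\omega_{g,n}(\cdot,z_I)$ has no poles on the unit circle except at $\pm1$ when $z_I$ is large, and if
\begin{equation}\label{LLE}
\omega_{g,n}(\iota z,z_I)=(A-W)_{g,n}(x;x_I)\,dx\prod_{i\in I}dx_i .
\end{equation}
The form $\omega_{0,1}$ is regular. We use the same word for a candidate $\tilde\omega$ at the level $(g,n)$, with its own $\tilde W=O(x^{-2})$ and $\tilde A=\mathcal O\tilde W+A^{\mathrm{st}}_{g,n}$. The following lemma runs in reverse the derivation of the abstract loop equations in \cite{BEO,Borot}.

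\begin{lemma}\label{lem:criterion}
Let $(g,n)\ne(0,1)$, and suppose that all $\omega_{g',n'}$ with $2g'+n'<2g+n$ are regular. Let $\tilde\omega$ be a regular candidate such that, for large $z_I$, the form $\tilde\omega-\mathcal E_{g,n}/\Delta$ has no pole on $|z|=1$. Then $\tilde W$ satisfies \eqref{SDE}.
\end{lemma}
\begin{proof}
Fix a large $z_I$ and omit the factors $dx_i$. Write $\tilde\omega=\omega^++\omega^-$ for the even and odd parts under $\iota$. By \eqref{LLE}, $\omega^+/dx$ is a holomorphic function of $x$ near $\Gamma$. Since $\omega_{0,1}=(A_{0,1}dx+\Delta)/2$,
\[
\mathcal Q:=\mathcal E_{g,n}+\omega_{0,1}(z)\tilde\omega(\iota z)+\tilde\omega(z)\omega_{0,1}(\iota z)=A_{0,1}\,dx\;\omega^+-\Delta\,\big(\omega^--\mathcal E_{g,n}/\Delta\big).
\]
The differential $\mathcal E_{g,n}$ is even. So the last product is even, holomorphic near the unit circle, and vanishes to order at least two at $\pm1$. Thus $\mathcal Q/dx^2$ is a holomorphic function of $x$ near $\Gamma$.

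Now substitute \eqref{LLE} for every factor of $\mathcal Q$ which contains $\iota z$. This gives $-\mathcal Q/dx^2$ as the first line of \eqref{SDE} plus $\sum_i(W-A)_{g,n-1}(x;x_{I\setminus i})/(x-x_i)^2$. That expression differs from $L_{g,n}$ by a function holomorphic near $\Gamma$. Hence $L_{g,n}$, which is holomorphic off $\Gamma$ and has polynomial growth, is a polynomial in $x$.
\end{proof}

\section{Fundamental bidifferential \texorpdfstring{$\omega_{0,2}$}{omega 0,2}}

The functions $\tau_k=z^k+z^{-k}$ are polynomials in $x(z)$. Define a symmetric matrix $\sT$, with finitely many nonzero entries, by
\[
d_zd_\zeta\,T_\lambda(x(z),x(\zeta))=\sum_{k,l\ge1}\sT_{kl}\,d\tau_k(z)\,d\tau_l(\zeta),
\]
and let $\sL=\operatorname{diag}(1,2,3,\dots)$. We identify a rational form $\eta=W\,dx$, holomorphic at $\infty$, with the sequence of coefficients in its expansion $\eta=\sum_{k\ge1}\eta_kz^{-k-1}dz$. Then $\mathcal O\eta:=(\mathcal OW)dx=\sum_k(2\sT\eta)_k\,d\tau_k$. Put $\mathcal T\eta=\eta+\iota^*\eta-\mathcal O\eta$. If the sequence is finitely supported, then
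\begin{equation}\label{Tfinite}
\mathcal T\eta=-\sum_k\big((\sL^{-1}+2\sT)\eta\big)_k\,d\tau_k .
\end{equation}
The injectivity assumed in \cite[Hypothesis 8.1]{AK} amounts to the invertibility of $\sL^{-1}+2\sT$.

\begin{proposition}\label{prop:omega02}
For all $\lambda\in[0,1]$, the matrix $\sL^{-1}+2\sT$ is invertible. Its inverse $\sC$ differs from $\sL$ in finitely many entries. The form $\omega_{0,2}$ is regular, and
\begin{equation}\label{omega02}
\omega_{0,2}(z,\zeta)=\frac{dz\,d\zeta}{(z-\zeta)^2}+\sum_{k,l\ge1}(\sC-\sL)_{kl}\,\frac{dz\,d\zeta}{z^{k+1}\zeta^{l+1}} .
\end{equation}
\end{proposition}
\begin{proof}
The matrix $\sT$ vanishes outside the block $k,l\le\deg V$, and it is zero at $\lambda=0$. So $\sC$ exists for small $\lambda$. Wherever it exists, let $\tilde\omega$ be the right side of \eqref{omega02}. For large $\zeta$,
\[
\hat B:=\frac{dx(z)\,dx(\zeta)}{(x(z)-x(\zeta))^2}=\frac{dz\,d\zeta}{(z-\zeta)^2}-\frac{dz\,d\zeta}{(z\zeta-1)^2}=\sum_{l\ge1}d\tau_l(z)\frac{d\zeta}{\zeta^{l+1}} .
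\]
Hence $\tilde\omega-\hat B=\sum_{k,l}\sC_{kl}z^{-k-1}\zeta^{-l-1}dz\,d\zeta$. Applying \eqref{Tfinite} to each column of $\sC$ gives $\mathcal T(\tilde\omega-\hat B)=-\hat B$, which is \eqref{LLE}. So $\tilde\omega$ is regular. It has no pole on $|z|=1$, and $\mathcal E_{0,2}=0$. By Lemmas \ref{lem:criterion} and \ref{lem:unique}, $\tilde\omega=\omega_{0,2}$ on every interval containing $0$ on which $\sC$ exists.

For small $\lambda$, therefore, $\sC_{kl}$ equals the limiting covariance $\hat\sC_{kl}$ of $\Tr\tau_k(H)$ and $\Tr\tau_l(H)$. By Theorem \ref{thm:expansion} and Proposition \ref{prop:onecut}, $\hat\sC_{kl}$ and $\sT_{kl}$ are analytic on all of $[0,1]$. So the identity $(\sL^{-1}+2\sT)\hat\sC=1$ on the finite block persists on $[0,1]$. Thus $\sC$ exists on the whole interval.
\end{proof}

\section{Blobbed topological recursion formula}

The form \eqref{omega02} has no residues, so we can define
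\[
\mathcal G(z,\zeta)=\int_{\iota\zeta}^{\zeta}\omega_{0,2}(z,\cdot),\qquad K(z,\zeta)=\frac{\mathcal G(z,\zeta)}{2\Delta(\zeta)} .
\]
Let $\mathcal V_{g,n}(x;z_I)$ be a primitive in $x$ of $A^{\mathrm{st}}_{g,n}(x;x_I)\prod_{i\in I}dx_i$. It is a polynomial in $x$, determined up to an irrelevant constant by the $\omega_{g',n'}$ with $2g'+n'<2g+n$.

\begin{theorem}\label{thm:BTR}
Consider the convergent ensemble \eqref{action} of type $(1,0)$ or $(0,1)$, with $V''>0$ and arbitrary coefficients in $\Sst$. The coefficients of the asymptotic expansion of its correlators define rational differentials $\omega_{g,n}$. The initial data $\omega_{0,1}$ and $\omega_{0,2}$ are given by Propositions \ref{prop:onecut} and \ref{prop:omega02}. For $2g-2+n>0$, the poles of $\omega_{g,n}$ lie only at $z_i\in\{0,\pm1\}$, and
\begin{equation}\label{BTR}
\omega_{g,n}(z,z_I)=\sum_{\epsilon=\pm1}\Res_{\zeta=\epsilon}K(z,\zeta)\,\mathcal E_{g,n}(\zeta;z_I)\;-\;\Res_{\zeta=0}\omega_{0,2}(z,\zeta)\,\mathcal V_{g,n}(x(\zeta);z_I).
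\end{equation}
\end{theorem}
\begin{proof}
We prove the statement, together with the regularity of $\omega_{g,n}$, for all $\lambda\in[0,1]$, by induction on $2g+n$. Denote the two terms on the right of \eqref{BTR} by $\omega^{\mathrm{pol}}$ and $\omega^{\mathrm{blob}}$, the minus sign included. By the induction hypothesis and \eqref{omega02}, they are rational, with poles only at $0,\pm1$ in each variable. They are analytic in $\lambda$, by Propositions \ref{prop:onecut} and \ref{prop:omega02}.

Let $\mathsf s=(\zeta^k-\zeta^{-k})_{k\ge1}$. Integrating \eqref{omega02} gives
\[
\mathcal G(z,\zeta)=\Big(\frac1{z-\zeta}-\frac1{z-1/\zeta}\Big)dz+\sum_k\big((\sC-\sL)\sL^{-1}\mathsf s\big)_k\frac{dz}{z^{k+1}} .
\]
As a form in $z$, the first term is odd under $\iota$ and has coefficient sequence $\mathsf s$. So $\mathcal T$ maps it to $-\sum_k(2\sT\mathsf s)_kd\tau_k$. By \eqref{Tfinite}, $\mathcal T$ maps the second term to the opposite form, because $(\sL^{-1}+2\sT)(\sC-\sL)\sL^{-1}=-2\sT$. Thus $\mathcal T\mathcal G=0$, and so $\mathcal T\omega^{\mathrm{pol}}=0$. Moreover, $\mathcal E_{g,n}/\Delta$ is odd, so the first term of $\mathcal G$ shows that $\omega^{\mathrm{pol}}$ has the same principal parts as $\mathcal E_{g,n}/\Delta$ at $z=\pm1$.

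Next, write $\mathcal V_{g,n}=\mathrm{const}+\sum_k\mathsf v_k\tau_k$. Taking the residue at $\zeta=0$ with \eqref{omega02} shows that $\omega^{\mathrm{blob}}$ has the finitely supported coefficient sequence $-\sC\mathsf v$. So its only pole in $z$ is at $0$, and \eqref{Tfinite} gives $\mathcal T\omega^{\mathrm{blob}}=d_z\mathcal V_{g,n}$.

The candidate $\tilde\omega=\omega^{\mathrm{pol}}+\omega^{\mathrm{blob}}$ therefore satisfies $\mathcal T\tilde\omega=A^{\mathrm{st}}_{g,n}\,dx\prod_idx_i$. By \eqref{Agn}, this is \eqref{LLE}. So $\tilde\omega$ is regular, and $\tilde\omega-\mathcal E_{g,n}/\Delta$ has no pole on the unit circle. Lemmas \ref{lem:criterion} and \ref{lem:unique} give $\tilde\omega=\omega_{g,n}$.
\end{proof}

Formula \eqref{BTR} is the formula of \cite[Theorem 9.1]{AK}, with the boundary integral written as a residue and the opposite sign convention for $\mathcal V_{g,n}$. It also settles the formal model without any convexity assumption. Indeed, the spectral curve at $\lambda=0$ does not depend on $V$, so every Taylor coefficient in $\lambda$ of either side is a polynomial in the coefficients of $V$. The condition $V''>0$ holds on a nonempty open set of polynomials of each positive even degree. Hence \eqref{BTR} holds for \emph{every} polynomial $V$, as an identity of formal power series in $\lambda$.

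\end{document}
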